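\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\H}{\mathbb H}
\newcommand{\calA}{\mathcal A}
\newcommand{\calB}{\mathcal B}
\newcommand{\calH}{\mathcal H}
\newcommand{\calL}{\mathcal L}
\newcommand{\calP}{\mathcal P}
\newcommand{\calQ}{\mathcal Q}
\newcommand{\calW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\II}{\mathrm{I\!I}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\PO}{\mathrm{PO}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
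\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title[Gothen components in higher dimension]{Almost-Fuchsian representations and Gothen components in higher dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct new components of representations of uniform lattices of $\SO(p,1)$ in $\SO(p,q+1)$.
Let $q\leq p$ be even and positive. Every closed arithmetic hyperbolic $p$-manifold of simplest type has a finite cover carrying representations whose invariant maximal submanifold in $\H^{p,q}$ is almost totally geodesic, but has a normal bundle of nonzero rational Euler class.
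The components of these representations consist of discrete, faithful and irreducible representations. For $p\geq3$ they are analogues of the Gothen components of surface groups.
The same construction gives hyperbolic metrics on vector bundles of nonzero Euler class over closed hyperbolic manifolds of every dimension.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Fix a closed oriented hyperbolic manifold $M$ of dimension $p\geq2$, with fundamental group $\Gamma$. The group $\PO(p,q+1)$ acts by isometries on the pseudo-hyperbolic space $\H^{p,q}$.
Beyrer--Kassel~\cite{BK25} proved that the $\H^{p,q}$-convex cocompact representations of $\Gamma$ fill entire connected components of $\Hom(\Gamma,\PO(p,q+1))$.
By Seppi--Smith--Toulisse~\cite{SST23}, each such representation $\rho$ preserves a unique complete maximal $p$-submanifold. Its normal bundle defines a vector bundle $N(\rho)$ of rank $q$ over $M$, which depends only on the component of $\rho$.

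For $p=q=2$ this invariant is well understood, see Collier--Tholozan--Toulisse~\cite{CTT19}. In genus $g$, the Euler number of $N(\rho)$ takes every value from $0$ to $4g-4$. The components where it is nonzero contain only irreducible representations. They are the Hitchin component and the components discovered by Gothen~\cite{Got01}, and the latter are not reached by deforming any Fuchsian representation.
For $p\geq3$, the components exhibited in~\cite{BK25} for a lattice $\Gamma$ contain a representation preserving a copy of $\H^p$ or of the anti-de Sitter space $\H^{p,1}$. When $q\geq2$, their rational Euler class is therefore zero.

Our main result is that the Euler class can be nonzero in every dimension and in every possible degree.

\begin{theorem*}[A]
Let $q$ be even with $2\leq q\leq p$, and let $M_0$ be a closed arithmetic hyperbolic $p$-manifold of simplest type. Let $d\geq1$ and $\eta>0$.
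There are a finite cover $M$ of $M_0$, a nonzero class $e\in H^q(M;\Q)$ and representations
$\rho_1,\dots,\rho_d:\pi_1M\to\SO_0(p,q+1)$ with the following property. Each $\rho_a$ admits an equivariant maximal spacelike embedding $f_a:\H^p\to\H^{p,q}$, whose normal bundle can be oriented over $M$ so that
\begin{equation*}
\sup\|\II_{f_a}\|<\eta\quad\text{and}\quad e(N(\rho_a))=a\cdot e\,.
\end{equation*}
\end{theorem*}

The range of $(p,q)$ is optimal, since the rational Euler class vanishes when $q$ is odd or larger than $p$. The rational Pontryagin classes of $N(\rho)$ always vanish (Proposition~\ref{prop:constraints}). So Theorem~A determines exactly which rational characteristic classes of $N(\rho)$ can be nonzero for a uniform lattice of $\SO(p,1)$.

\begin{corollary}\label{cor:components}
The representations $\rho_1,\dots,\rho_d$ lie in $d$ distinct connected components of $\Hom(\pi_1M,\PO(p,q+1))$. Every representation in these components is discrete, faithful and irreducible. Both statements remain true after restriction to any subgroup of finite index.
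\end{corollary}

In particular, no finite cover allows $\rho_a$ to be deformed to a representation preserving a copy of $\H^p$ or of $\H^{p,1}$. The new components are also higher higher Teichm\"uller spaces of the kind singled out in~\cite{BK25}:

\begin{corollary}\label{cor:dense}
The representations $\rho_a$ can be chosen Zariski dense, and such that their components are not reduced to one conjugacy class.
\end{corollary}

The proof works in the Riemannian signature as well. The resulting statement, Theorem~\ref{thm:hyp}, gives convex cocompact hyperbolic metrics on vector bundles of rank $q$ and nonzero Euler class over $M$.

The method has limits. It needs many totally geodesic hypersurfaces, and it controls neither the degree of the cover nor the divisibility of $e$. It says nothing about the case $q=1$.

\subsection{Comparison with the case of $\PU(2,1)$}
Our strategy is taken from Bronstein's construction~\cite{Bro24} of nonmaximal convex cocompact surface groups in $\PU(2,1)$. There, the normal bundle of a totally geodesic curve is twisted by a line bundle of fixed degree over covers of growing genus. The curvature of the twist tends to zero, so a small second fundamental form is enough to account for it. The immersion obtained is almost-Fuchsian, which gives discreteness, while the degree places the representation in a new component.

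We also spread the curvature of a nontrivial bundle over a large cover and absorb it in a small second fundamental form. The difficulty is that for $p\geq3$ the curvature equations are overdetermined, and there are no holomorphic sections to start from.
We concentrate the second fundamental form along totally geodesic hypersurfaces instead. The equations then reduce to one orthogonality relation at each crossing of two hypersurfaces. If the crossing is oblique, this relation creates a small amount of normal curvature. Subgroup separability provides covers in which these contributions add up to an integral class. It plays the role that balanced sections and the spectral gap play in~\cite{Bro24}.

\subsection{Some context: higher Teichm\"uller spaces and almost-Fuchsian representations}
\subsubsection{Components in higher dimension}
Wienhard~\cite[\S14]{Wie18} proposed to look for components of discrete and faithful representations of fundamental groups of manifolds of dimension at least $3$. Barbot~\cite{Bar15} found such components in $\SO_0(p,2)$, and~\cite{BK25} extended his theorem to all $q$.
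Barbot also asked whether all quasi-Fuchsian representations in $\SO_0(p,2)$ are deformations of Fuchsian ones; see also~\cite[Question 5.2]{BBD12}. Lee--Marquis~\cite{LM19} and Monclair--Schlenker--Tholozan~\cite{MST23} gave exotic examples for groups which are not lattices.
In higher codimension, the case of surfaces suggests the following version of the problem. We have not found it in print in this form.

\begin{question}
Does a uniform lattice of $\SO(p,1)$, $p\geq3$, have Gothen components? That is, does it have $\H^{p,q}$-convex cocompact representations with nonzero rational Euler class?
\end{question}

Theorem~A answers it positively. To our knowledge, no example was known for any $p\geq3$.

\subsubsection{Almost-Fuchsian representations and disc bundles}
Almost-Fuchsian surfaces go back to Uhlenbeck~\cite{Uhl83}. Hyperbolic metrics on nontrivial plane bundles over surfaces are due to Gromov--Lawson--Thurston~\cite{GLT88}, Kuiper~\cite{Kui88} and Kapovich~\cite{Kap89}, and almost-Fuchsian ones to Bronstein~\cite{Bro23,Bro24}. Belegradek~\cite{Bel97} obtained hyperbolic metrics on some plane bundles over closed hyperbolic $3$-manifolds. He also proved that over a given closed hyperbolic manifold of dimension at least $3$, only finitely many orientable bundles of a given rank are hyperbolic~\cite{Bel98}.

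\subsubsection{Bending and arithmetic manifolds}
Several of our ingredients have well-known sources. Bending along hypersurfaces is due to Johnson--Millson~\cite{JM87}. Reading an Euler class at the corners of a piecewise geodesic submanifold is the method of~\cite{GLT88}, and spacelike bendings around a submanifold of codimension $2$ appear in~\cite{MST23}. Attaching commuting involutions to crossing walls is the device by which Haglund--Wise~\cite{HW08} map special groups to right-angled Coxeter groups. The congruence argument and the geodesic cycles of Section~\ref{sec:balanced} follow Millson~\cite{Mil76} and Millson--Raghunathan~\cite{MR81}.

\section{Spacelike immersions in pseudo-hyperbolic space}
\subsection{The curvature equations}
\begin{notation}
Let $\eps=\pm1$. We endow $V=\R^{p,1}\oplus\R^q$ with the form
\begin{equation*}
\la x+u,x+u\ra=\la x,x\ra+\eps|u|^2\,,
\end{equation*}
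and set $X=\{v\in V:\la v,v\ra=-1\}$. The quotient $X/\pm1$ is $\H^{p,q}$ if $\eps=-1$, and $\H^{p+q}$ if $\eps=1$. Theorem~A concerns $\eps=-1$, but Sections~\ref{sec:AF} to~\ref{sec:balanced} are valid for both signs.

We view $\H^p$ in $\R^{p,1}$, and let $\SO_0(p,1)$ act trivially on $\R^q$. Throughout, $\Gamma<\SO_0(p,1)$ is a torsion-free uniform lattice and $M=\Gamma\backslash\H^p$.
\end{notation}

An immersion $f:\H^p\to X$ is \emph{spacelike} if its induced metric is Riemannian. The form $\eps\la\cdot,\cdot\ra$ is then positive definite on the normal bundle $N$, and we use it to measure the second fundamental form $\II_f$. We call $f$ \emph{maximal} if $\tr\II_f=0$; for $\eps=1$ the usual word is minimal.

If $f$ is equivariant under $\rho:\Gamma\to\OO(V)$, the flat bundle of $\rho$ splits as
\begin{equation}\label{eq:split}
\R f\oplus TM\oplus N\,.
\end{equation}
Its flatness amounts to the equations of Gauss, Codazzi and Ricci. The last one expresses the curvature of $N$ as a quadratic function of $\II_f$. A small second fundamental form thus forces $N$ to be almost flat.

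We will use the following results. The definition of $\H^{p,q}$-convex cocompactness is in~\cite{DGK18}; we only need the properties listed here.

\begin{theorem}\label{thm:known}
Let $\eps=-1$ and $q\geq1$, and consider representations $\rho:\Gamma\to\PO(p,q+1)$.
\begin{enumerate}
\item \cite[\S1.4]{BK25} A $\rho$-equivariant spacelike immersion of $\H^p$ is an embedding. If one exists, then $\rho$ is discrete, faithful and $\H^{p,q}$-convex cocompact.
\item \cite[Theorem 1.3]{BK25} The $\H^{p,q}$-convex cocompact representations form a union of connected components of $\Hom(\Gamma,\PO(p,q+1))$.
\item \cite{DGK18} They are $P_1$-Anosov. In particular, nontrivial elements are proximal. The limit set $\Lambda$, which is the closure of the set of attracting lines, is minimal under every subgroup of finite index.
\item \cite{SST23} Each of them preserves a unique complete maximal $p$-submanifold $S_\rho$. It is diffeomorphic to $\R^p$, has compact quotient, lies in the convex hull of $\Lambda$, and varies continuously with $\rho$ in the $C^\infty_{\mathrm{loc}}$ topology.
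\end{enumerate}
\end{theorem}

The manifold $\rho(\Gamma)\backslash S_\rho$ is homotopy equivalent to $M$. We denote by $N(\rho)$ the pullback of its normal bundle to $M$. By (4), the isomorphism class of $N(\rho)$ is constant on each component.

\subsection{Constraints from the normal bundle}
\begin{proposition}\label{prop:constraints}
Let $\rho$ be $\H^{p,q}$-convex cocompact.
\begin{enumerate}
\item The rational Pontryagin classes of $N(\rho)$ vanish.
\item If $N(\rho)$ is orientable with nonzero rational Euler class, then the restriction of $\rho$ to every subgroup of finite index is irreducible.
\end{enumerate}
\end{proposition}
\begin{proof}
Lift $S_\rho$ to $X$, and lift $\rho$ to the representation in $\OO(V)$ preserving this lift.

(1) Flat bundles have trivial rational Pontryagin classes. This applies to $TM\oplus\R$. By the homotopy invariance of higher signatures for nonpositively curved manifolds~\cite{Mis74}, the rational Pontryagin classes of $\rho(\Gamma)\backslash S_\rho$ vanish as well. The splitting~\eqref{eq:split} along $S_\rho$ then gives the claim.

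(2) Let $E$ be the span of $\Lambda$. It contains $S_\rho$, so $E^\perp$ lies in every normal space of $S_\rho$. Thus $E^\perp$ defines a flat orthogonal subbundle of $N(\rho)$. If it were nonzero, $N(\rho)$ would have a metric connection with zero Euler form. Hence $E=V$.

Let $U\neq0$ be a subspace invariant under a subgroup $\Gamma'$ of finite index. Since $\Lambda$ spans $V$, some $\gamma\in\Gamma'$ has a repelling line which is not orthogonal to $U$. Iterating $\gamma$ shows that its attracting line lies in $U$. By minimality $U$ contains all the lines of $\Lambda$, so $U=V$.
\end{proof}

\section{Almost-Fuchsian immersions}\label{sec:AF}
The immersions we build are at first only close to maximal. This section corrects them, with estimates that do not depend on $\Gamma$. Fix a point $o\in\H^p$ and a Euclidean norm on $V$.

\begin{definition}
A smooth map $f:\H^p\to X$ is \emph{$\delta$-Fuchsian} if the following holds for every $x_0\in\H^p$. There are $g\in\SO_0(p,1)$ with $g(o)=x_0$ and $h\in\OO(V)$ such that $h^{-1}\circ f\circ g$ is $\delta$-close to the inclusion in $C^4(B(o,\frac12))$.
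\end{definition}

\begin{proposition}\label{prop:maximal}
For every $\eta>0$ there is $\delta=\delta(p,q,\eta)>0$ with the following property. A $\rho$-equivariant $\delta$-Fuchsian map $f$ is a spacelike immersion. Moreover, there is a $\rho$-equivariant maximal spacelike immersion $f'$ with $\sup\|\II_{f'}\|<\eta$, whose normal bundle over $M$ is isomorphic to that of $f$.
\end{proposition}
\begin{proof}
The first claim is clear. Let $N\to M$ be the normal bundle of $f$. For a small section $s$ of $N$, set
\begin{equation*}
f_s=\frac{f+s}{\sqrt{1-\la s,s\ra}}\,,
\end{equation*}
and let $\calH(s)$ be the orthogonal projection to $N$ of $\tr\II_{f_s}$. When $s$ is $C^1$-small, this projection is an isomorphism from the normal bundle of $f_s$ to $N$. So it is enough to solve $\calH(s)=0$ with $s$ small in $C^{2,\alpha}$.

On each ball, trivialize $N$ by projecting the basis of $h\R^q$. Then $\calH$ is a quasilinear operator whose coefficients are universal smooth functions of $(s,ds)$ and of the $3$-jet of $h^{-1}fg$. If $h^{-1}fg$ is the inclusion, then $\calH(0)=0$ and the linearization of $\calH$ is $\Delta-p$.
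Let $\calL=\Delta^N-p$, where $\Delta^N$ is the Laplacian of the normal connection. It follows that $\calH(s)=\calH(0)+\calL s+\calQ(s)$, where $\calQ(0)=0$ and
\begin{equation*}
\|\calH(0)\|_{0,\alpha}\leq C\delta,\qquad
\|\calQ(s)-\calQ(s')\|_{0,\alpha}\leq C\big(\delta+\|s\|_{2,\alpha}+\|s'\|_{2,\alpha}\big)\|s-s'\|_{2,\alpha}\,.
\end{equation*}
Here and below, $C$ depends only on $p$, $q$ and a fixed $\alpha\in(0,1)$.

The operator $\calL$ is self-adjoint and negative on the closed manifold $M$, hence invertible. At a maximum of $|s|^2$ we have $p|s|\leq|\calL s|$. With the Schauder estimates on balls of $\H^p$, this gives $\|s\|_{2,\alpha}\leq C\|\calL s\|_{0,\alpha}$.
For small $\delta$, the map $s\mapsto-\calL^{-1}(\calH(0)+\calQ(s))$ is therefore a contraction of a ball of radius $O(\delta)$ in $C^{2,\alpha}$. Its fixed point $s$ is smooth by elliptic regularity, and $f'=f_s$ has $\|\II_{f'}\|=O(\delta)$.
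\end{proof}

\section{The curvature equations of folded immersions}\label{sec:fold}
From now on $q=2k$, and we write $\R^q=\C_1\oplus\dots\oplus\C_k$, each factor being a copy of $\C$.

\subsection{Wall systems}
A \emph{wall} is a cooriented totally geodesic hyperplane $P\subset\H^p$. We denote by $\nu_P\in\R^{p,1}$ its unit normal, and set $t_P(x)=\la x,\nu_P\ra$. This is the hyperbolic sine of the signed distance to $P$.

\begin{definition}
A \emph{wall system} for $\Gamma$, of separation $L\geq2$, consists of $\Gamma$-invariant families of walls $\calA_1,\calB_1,\dots,\calA_k,\calB_k$ and of numbers $\kappa_1,\dots,\kappa_k\in(0,1)$ satisfying the conditions below. The walls of $\calA_j\cup\calB_j$ are said to have \emph{index} $j$.
\begin{enumerate}
\item Two distinct walls of the same family are at distance at least $L$.
\item Two walls of different families either cross transversally or are at distance at least $L$.
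\item If $P\in\calA_j$ crosses $Q\in\calB_j$, then $\la\nu_P,\nu_Q\ra=\kappa_j$.
\item Crossing walls of different indices are orthogonal.
\end{enumerate}
\end{definition}

Each family $\calP$ is locally finite and projects to a closed cooriented hypersurface of $M$. Let $[\calP]\in H^1(M;\Z)$ be its Poincar\'e dual. The \emph{class} of the system is
\begin{equation*}
c=[\calA_1]\cup[\calB_1]\cup\dots\cup[\calA_k]\cup[\calB_k]\in H^q(M;\Q)\,.
\end{equation*}
A wall system for $\Gamma$ is also one for any subgroup of finite index, and its class is then the pullback of $c$.

A \emph{chamber} is a component of the complement of all the walls. Fix a chamber $D_0$. Let $\sigma_j(D)=\pm1$ be the parity of the number of walls of index $j$ separating $D$ from $D_0$.
Suppose that $P\in\calA_j$ crosses $Q\in\calB_j$. The set of points at distance less than $1$ from both $P$ and $Q$ is convex, and meets no other wall of index $j$. We denote by $\sigma(P,Q)$ the value of $\sigma_j$ on the part of this set where $t_P<0$ and $t_Q<0$.

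\begin{definition}
A wall system is \emph{$n$-balanced} if the functions $\sigma_j$ are $\Gamma$-invariant, and there is a $\Gamma$-invariant function $\ell$ from the set of walls to $\Z/n\Z$ such that
\begin{equation}\label{eq:label}
\ell(Q)=\ell(P)+\sigma(P,Q)\quad\text{whenever $P\in\calA_j$ crosses $Q\in\calB_j$.}
\end{equation}
\end{definition}

\begin{theorem}\label{thm:fold}
For every $\delta>0$ there is $\lambda_0=\lambda_0(p,q,\delta)\in(0,1)$ with the following property. Consider an $n$-balanced wall system of class $c$. For each $j$, let $\omega_j\in\frac{2\pi}{n}\Z\cap(0,\pi)$ and $\lambda_j,\lambda_j'\in(0,\lambda_0)$ satisfy
\begin{equation}\label{eq:gauss}
\kappa_j\lambda_j\lambda_j'+\eps\sqrt{1-\eps\lambda_j^2}\sqrt{1-\eps\lambda_j'^2}\,\cos\omega_j=0\,.
\end{equation}
Then there are a representation $\rho:\Gamma\to\OO(V)$, depending continuously on the $\lambda_j,\lambda_j'$, and a $\rho$-equivariant $\delta$-Fuchsian spacelike immersion $f$. The normal bundle $N$ of $f$ can be oriented over $M$ so that
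\begin{equation}\label{eq:ricci}
e(N)=\prod_{j=1}^k\Big(\frac{2\omega_j}{\pi}-1\Big)\cdot c\quad\text{in }H^q(M;\R)\,.
\end{equation}
\end{theorem}

\begin{remark}
Equation~\eqref{eq:gauss} is a discrete Gauss equation: it allows $\H^p$ to be folded isometrically along two crossing walls. Equation~\eqref{eq:ricci} is the integrated Ricci equation. For orthogonal walls we would have $\omega_j=\frac\pi2$, and no Euler class.
\end{remark}

The rest of this section proves Theorem~\ref{thm:fold}. We write $\lambda$ for the largest of the $\lambda_j,\lambda'_j$. The constants in $O(\lambda)$ depend only on $p$ and $q$.

\subsection{The folded representation}
Set $\lambda_P=\lambda_j$ for $P\in\calA_j$, and $\lambda_P=\lambda'_j$ for $P\in\calB_j$. For a wall $P$ of index $j$, define
\begin{equation*}
u_P=e^{i\omega_j\ell(P)}\in\C_j\,,\qquad m_P=-\eps\lambda_P\nu_P+\sqrt{1-\eps\lambda_P^2}\;u_P\in V\,.
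\end{equation*}
The vector $u_P$ is well defined because $n\omega_j\in2\pi\Z$. We have $\la m_P,m_P\ra=\eps$ and $m_{\gamma P}=\gamma m_P$. Moreover,
\begin{equation}\label{eq:orth}
\la m_P,m_Q\ra=0\quad\text{whenever $P$ and $Q$ cross.}
\end{equation}
If the indices differ, this is condition (4). Otherwise $u_P$ and $u_Q$ make an angle $\omega_j$, and it is~\eqref{eq:gauss}.

Let $R_P\in\OO(V)$ be the reflection along $m_P$. On $\R^{p,1}$ it is given by
\begin{equation}\label{eq:reflection}
R_P\xi=\xi+2\lambda_P\la\xi,\nu_P\ra m_P\,,
\end{equation}
so it fixes $P$ pointwise. By~\eqref{eq:orth}, the reflections of crossing walls commute.

Given two chambers $D$ and $D'$, set $h(D,D')=R_{P_1}\cdots R_{P_r}$, where $P_1,\dots,P_r$ are the walls crossed successively by a generic path from $D$ to $D'$. The walls through a point have independent normals. So a generic homotopy changes this word only by the relations $R_P^2=1$, and $R_PR_Q=R_QR_P$ for crossing walls. Hence $h(D,D')$ does not depend on the path, and
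\begin{equation*}
h(D,D')h(D',D'')=h(D,D'')\,,\qquad h(\gamma D,\gamma D')=\gamma\,h(D,D')\,\gamma^{-1}\,.
\end{equation*}
Write $h_D=h(D_0,D)$. These identities show that $\rho(\gamma)=h_{\gamma D_0}\gamma$ is a representation, and that
\begin{equation}\label{eq:equiv}
h_{\gamma D}\,\gamma=\rho(\gamma)\,h_D\,.
\end{equation}
Thus the map equal to $x\mapsto h_Dx$ on each chamber $D$ is continuous and $\rho$-equivariant.

\subsection{Smoothing}
Fix a smooth even convex function $\chi$ with $\chi(t)=|t|$ for $|t|\geq\frac12$. For $x$ in a chamber $D$, set
\begin{equation}\label{eq:global}
F(x)=h_D\Big(x-\sum_P\lambda_P\sgn(t_P(x))\big(\chi(t_P(x))-|t_P(x)|\big)m_P\Big)\,.
\end{equation}
The sum runs over all walls and is locally finite. By~\eqref{eq:equiv}, $F$ is $\rho$-equivariant.

Let $x_0\in\H^p$ and $U=B(x_0,\frac12)$. Let $\calW$ be the set of walls at distance less than $1$ from $x_0$. These walls cross pairwise, so there is at most one in each family. All other walls satisfy $|t_P|>\frac12$ on $U$. Since the reflections $R_P$, $P\in\calW$, commute, there is $h\in\OO(V)$ such that
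\begin{equation}\label{eq:chart}
h_D=h\prod_{P\in\calW,\ t_P|_D>0}R_P\qquad\text{for every chamber $D$ meeting $U$.}
\end{equation}
Combining this with~\eqref{eq:orth} and~\eqref{eq:reflection}, we find on $U$
\begin{equation}\label{eq:local}
F(x)=h\Big(x+\sum_{P\in\calW}\lambda_P\big(t_P(x)+\chi(t_P(x))\big)m_P\Big)\,.
\end{equation}
Hence $F$ extends smoothly across the walls. After moving $x_0$ to $o$, the vectors $m_P$ and $\nu_P$ for $P\in\calW$ are uniformly bounded, so $h^{-1}F$ is $O(\lambda)$-close to the inclusion in $C^4(U)$. For small $\lambda_0$, the map
\begin{equation*}
f=F/\sqrt{-\la F,F\ra}
\end{equation*}
is therefore a $\rho$-equivariant $\delta$-Fuchsian spacelike immersion.

\subsection{Splitting the normal bundle}
The right-hand sides of~\eqref{eq:global} and~\eqref{eq:local} make sense, and agree, for $x$ in an open subset of $\R^{p,1}$. Their differential at $x\in U$ is the linear map $h\Phi_x:\R^{p,1}\to V$, where
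\begin{equation}\label{eq:Phi}
\Phi_x(\xi)=\xi+\sum_{P\in\calW}\lambda_P(1+s_P)\la\xi,\nu_P\ra m_P\,,\qquad s_P=\chi'(t_P(x))\in[-1,1]\,.
\end{equation}
So the spaces $N'_x=(h\Phi_x\R^{p,1})^\perp$ do not depend on $x_0$, and they form a bundle $N'$ over $M$. Both $N'_x$ and $N_x$ are $O(\lambda)$-close to $h\R^q$. Orthogonal projection is therefore an isomorphism $N'\simeq N$.

Let $W_j$ be the span of the normals of the walls of index $j$ in $\calW$. It is positive definite, of dimension at most $2$. The spaces $W_j\oplus\C_j$ are mutually orthogonal. The map $\Phi_x$ sends $W_j$ into $W_j\oplus\C_j$, and is the identity on the orthogonal complement of $\bigoplus W_j$ in $\R^{p,1}$. Hence $N'_x$ is the orthogonal sum of the planes
\begin{equation*}
N^j_x=h\big((W_j\oplus\C_j)\cap(\Phi_xW_j)^\perp\big)\,.
\end{equation*}
If $x$ lies in the chamber $D$, then $h_D^{-1}N'_x$ is a graph over $\R^q$. By~\eqref{eq:chart}, the plane $h_D^{-1}N^j_x$ lies in $W_j\oplus\C_j$, so it is the part of this graph above $\C_j$. This description does not involve $x_0$. We obtain a splitting $N'=N^1\oplus\dots\oplus N^k$ over $M$.

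Orient $N^j_x$ so that the projection of $h_D^{-1}N^j_x$ to $\C_j$ has sign $\sigma_j(D)$. Up to $O(\lambda)$, the map $R_P$ acts on $\C_j$ as a reflection if $P$ has index $j$, and as the identity otherwise. By~\eqref{eq:chart}, the projection of $h^{-1}N^j_x$ to $\C_j$ thus has sign
\begin{equation}\label{eq:sign}
\sigma_j(D)\cdot(-1)^{\#\{P\in\calW\text{ of index }j\,:\ t_P|_D>0\}}\,.
\end{equation}
This number is the same for all chambers meeting $U$, so the orientation extends across the walls. It is $\Gamma$-invariant because $\sigma_j$ is.

\subsection{The Euler class}
Theorem~\ref{thm:fold} now follows from the next lemma.

\begin{lemma}
The real Euler class of $N^j$ is $\big(\frac{2\omega_j}{\pi}-1\big)[\calA_j]\cup[\calB_j]$.
\end{lemma}
\begin{proof}
Endow $N^j$ with the orthogonal projection of the flat connection. On $U$, the plane $N^j_x$ depends only on the numbers $s_P$ for $P\in\calW$ of index $j$. So $N^j$ is flat on $U$, unless $\calW$ contains two walls $P\in\calA_j$ and $Q\in\calB_j$. In that case $N^j$ is pulled back, with its connection, from a bundle over the square $[-1,1]^2$ with coordinates $(s,s')=(s_P,s_Q)$. We compute the total curvature of this bundle, omitting $h$ from the notation.

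Let $\Pi$ be the orthogonal projection of $W_j\oplus\C_j$ onto the orthogonal complement $Y$ of $m_P$ and $m_Q$. Since $u_P$ and $u_Q$ are independent, $\Pi:W_j\to Y$ is an isomorphism. For $\xi\in W_j$, equation~\eqref{eq:Phi} reads
\begin{equation*}
\Phi(\xi)=\Pi\xi+s\,\lambda_P\la\xi,\nu_P\ra m_P+s'\lambda_Q\la\xi,\nu_Q\ra m_Q\,.
\end{equation*}
Define $y,y'\in Y$ by $\la y,\Pi\xi\ra=-\eps\lambda_P\la\xi,\nu_P\ra$ and $\la y',\Pi\xi\ra=-\eps\lambda_Q\la\xi,\nu_Q\ra$. Then
\begin{equation*}
\mathbf n(s)=m_P+sy\,,\qquad\mathbf n'(s')=m_Q+s'y'
\end{equation*}
form a basis of $N^j$. Let $\theta(s,s')\in(0,\pi)$ be their angle. Their norms are even functions and $\la\mathbf n,\mathbf n'\ra=ss'\la y,y'\ra$. Hence
\begin{equation*}
\theta(-s,s')=\theta(s,-s')=\pi-\theta(s,s')\,.
\end{equation*}

At $(s,s')=(-1,-1)$, the map $\Phi$ is the inclusion of $W_j$ and $N^j=\C_j$. There $\mathbf n$ is orthogonal to $m_Q$ and satisfies $\la\mathbf n,m_P\ra=\eps$, and symmetrically for $\mathbf n'$. So up to positive factors, $(\mathbf n,\mathbf n')$ is the basis of $\C_j$ dual to $(u_P,u_Q)$. This has two consequences.
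First, $\theta(-1,-1)=\pi-\omega_j$. Second, $(\mathbf n,\mathbf n')$ projects to a basis of $\C_j$ oriented like $(u_P,u_Q)$, that is with sign $\sigma(P,Q)$ by~\eqref{eq:label}. The sign~\eqref{eq:sign} is also $\sigma(P,Q)$. Therefore $(\mathbf n,\mathbf n')$ is a positive basis of $N^j$ \emph{at every crossing}.

Let $(e_1,e_2)$ be the positive orthonormal frame with $e_1=\mathbf n/|\mathbf n|$, and write $\nabla e_1=\varpi\,e_2$. The Euler form is $-\frac{1}{2\pi}d\varpi$. Along the sides $s=\pm1$, the vector $e_1$ is constant, so $\varpi=0$. Along the sides $s'=\pm1$, the vector $\mathbf n'$ is constant, so $\varpi=-d\theta$. By Stokes' formula,
\begin{equation*}
\int_{[-1,1]^2}d\varpi=\theta(1,1)+\theta(-1,-1)-\theta(1,-1)-\theta(-1,1)=2\pi-4\omega_j\,.
\end{equation*}

The Euler form of $N^j$ is thus the sum, over all crossing pairs $(P,Q)\in\calA_j\times\calB_j$, of the pullback by $(t_P,t_Q)$ of one $2$-form $\zeta$ on $\R^2$. This form is supported in $[-\frac12,\frac12]^2$ and has integral $\frac{2\omega_j}{\pi}-1$. Hence it differs from
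\begin{equation*}
\Big(\frac{2\omega_j}{\pi}-1\Big)\cdot\tfrac12\chi''(t)\,dt\wedge\tfrac12\chi''(t')\,dt'
\end{equation*}
by the differential of a form with compact support in $(-1,1)^2$. The sum of the pullbacks of this primitive is a $\Gamma$-invariant $1$-form. Finally, $\sum_{P\in\calA_j}\frac12\chi''(t_P)\,dt_P$ represents $[\calA_j]$, and likewise for $\calB_j$. The lemma follows.
\end{proof}

\section{Construction of balanced wall systems}\label{sec:balanced}
Let $\mathbb K\subset\R$ be a totally real number field with ring of integers $\mathfrak o$. Consider a quadratic form on $\mathbb K^{p+1}$ with coefficients in $\mathfrak o$, of signature $(p,1)$, whose other Galois conjugates are positive definite. A lattice is \emph{arithmetic of simplest type} if it is commensurable with the group of $\mathfrak o$-points of the special orthogonal group of such a form. It is uniform exactly when the form is anisotropic over $\mathbb K$. When $p$ is even, every arithmetic lattice is of this type.

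\begin{theorem}\label{thm:balanced}
Let $\Gamma_0$ be a uniform arithmetic lattice of simplest type, and let $q=2k\leq p$. Some subgroup of finite index of $\Gamma_0$ has a wall system with the following properties.
\begin{enumerate}
\item Its class is nonzero.
\item There are two chambers $D_0,D_1$, separated by a single wall, which belongs to $\calA_1$. Their stabilizers are Zariski dense in $\SO(p,1)$.
\item For every $n$, it is $n$-balanced for a further subgroup of finite index.
\end{enumerate}
\end{theorem}

We will use the following separability theorem. Bergeron--Haglund--Wise~\cite{BHW11} proved it for one subgroup, and Minasyan~\cite{Min06} showed that the case of products follows.

\begin{theorem}\label{thm:sep}
In a uniform arithmetic lattice of simplest type, quasiconvex subgroups and products of two quasiconvex subgroups are closed in the profinite topology.
\end{theorem}

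The same then holds for the double cosets $B\gamma A=\gamma(\gamma^{-1}B\gamma)A$. We also use a standard remark. If the translates of a closed set $Y\subset\H^p$ under a uniform lattice form a locally finite family, then the stabilizer of $Y$ acts cocompactly on $Y$. If moreover $Y$ is quasiconvex, so is its stabilizer.

\subsection{Congruence covers}
We may assume that $\Gamma_0$ is torsion-free, lies in $\SO_0(p,1)$ and preserves $\mathfrak o^{p+1}$. Choose pairwise orthogonal nonzero vectors $w_0,\dots,w_p\in\mathfrak o^{p+1}$, with $w_0$ timelike. Set
\begin{equation*}
v_{2j-1}=w_{2j-1},\quad v_{2j}=w_{2j-1}+w_{2j}\quad(1\leq j\leq k),\qquad v_i=w_i\quad(q<i\leq p)\,.
\end{equation*}
Let $P_i$ be the wall with normal $\nu_i=v_i/|v_i|$. Then $\kappa_j=\la\nu_{2j-1},\nu_{2j}\ra$ lies in $(0,1)$, and all other pairs of normals are orthogonal.

\begin{lemma}\label{lem:congruence}
For every $L\geq2$ there is a subgroup $\Gamma_*$ of finite index in $\Gamma_0$ such that, for all $\gamma\in\Gamma_*$ and all $i,i'$,
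\begin{equation*}
\la\gamma\nu_i,\nu_{i'}\ra=\la\nu_i,\nu_{i'}\ra\quad\text{or}\quad|\la\gamma\nu_i,\nu_{i'}\ra|\geq\cosh L\,.
\end{equation*}
If $i=i'$, the first case implies $\gamma\nu_i=\nu_i$.
\end{lemma}
\begin{proof}
Let $\Gamma_*$ consist of the elements congruent to the identity modulo a large integer $m$. The number $z=\la\gamma v_i,v_{i'}\ra-\la v_i,v_{i'}\ra$ lies in $m\mathfrak o$. Its other Galois conjugates are bounded independently of $\gamma$ and $m$, by the Cauchy--Schwarz inequality. If $z\neq0$, its norm is at least $m$ in absolute value, so $|z|$ is as large as we wish. If $i=i'$ and $z=0$, then $\gamma v_i-v_i$ is isotropic, hence zero.
\end{proof}

In the second case of the lemma, $\gamma P_i$ and $P_{i'}$ are at distance at least $L$. Consequently, any subfamilies $\calP_i\subset\Gamma_*P_i$, $1\leq i\leq q$, which are invariant under a subgroup of finite index, form a wall system of separation $L$ for that subgroup. Here $\calA_j=\calP_{2j-1}$ and $\calB_j=\calP_{2j}$. The numbers $\kappa_j$ do not depend on $L$, so we may fix $L$ as large as Lemma~\ref{lem:label} below requires.

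\subsection{A nonzero class}
\begin{lemma}\label{lem:class}
The subfamilies $\calP_i$ can be chosen so that properties (1) and (2) of Theorem~\ref{thm:balanced} hold.
\end{lemma}
\begin{proof}
Choose two points at infinity which lie strictly on opposite sides of $P_1$, and strictly on the same side of each of $P_2,\dots,P_q$. Take Zariski dense Schottky subgroups $\Lambda_0,\Lambda_1$ of $\Gamma_*$ with limit sets close to these two points. They are obtained by conjugating one such subgroup by high powers of suitable elements. The convex hulls $C_0,C_1$ of their limit sets miss $P_1,\dots,P_q$. Let $I$ be a geodesic segment from $C_0$ to $C_1$. It crosses $P_1$ and misses $P_2,\dots,P_q$.

For $0\leq i\leq q$, let $Z_i=P_{i+1}\cap\dots\cap P_p$, with $Z_p=\H^p$. It has dimension $i$, and $Z_{i-1}=Z_i\cap P_i$. By Lemma~\ref{lem:congruence}, an element of $\Gamma_*$ preserving $Z_i$ fixes $\nu_{i+1},\dots,\nu_p$, so it preserves the orientation of $Z_i$. The quotient of $Z_i$ by its stabilizer in any subgroup of finite index is thus a closed oriented manifold.

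We construct subgroups of finite index $\Gamma_*=G_0\supset G_1\supset\dots\supset G_q$, and set $\calP_i=G_iP_i$, so that:
\begin{itemize}
\item[(a)] $[\calP_1]\cup\dots\cup[\calP_i]$ is nonzero on the quotient of $Z_i$ by its stabilizer in $G_i$;
\item[(b)] no wall of $\calP_i$ meets $C_0\cup C_1\cup I$, except $P_1$ when $i=1$.
\end{itemize}
For $i=0$ there is nothing to prove. Assume $G_{i-1}$ is given, and let $A$ and $B$ be the stabilizers of $P_i$ and $Z_i$ in $G_{i-1}$. Call $\gamma\in G_{i-1}$ \emph{bad} if $\gamma P_i$ meets $Z_i$ and $\gamma\notin BA$, or if $\gamma P_i$ meets $C_0\cup C_1\cup I$ and is not $P_1$.
By local finiteness and cocompactness, the bad elements form a finite union of sets of the form $B\gamma A$, $(\Lambda_0\cap G_{i-1})\gamma A$, $(\Lambda_1\cap G_{i-1})\gamma A$ or $\gamma A$. The identity is not bad. By Theorem~\ref{thm:sep}, some subgroup $G_i$ of finite index contains no bad element. This gives (b).

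Every wall of $\calP_i$ meeting $Z_i$ is now of the form $bP_i$ with $b\in B$, and it cuts $Z_i$ transversally along $bZ_{i-1}$. So $\calP_i$ cuts out a nonempty hypersurface in the quotient of $Z_i$. Each of its components covers the quotient of $Z_{i-1}$ considered at step $i-1$. These coverings all have degrees of the same sign, because $B$ preserves the orientation of $Z_i$ and the coorientations of the walls.
The classes $[\calP_1],\dots,[\calP_{i-1}]$ are pulled back from $G_{i-1}\backslash\H^p$. Hence the number in (a) is, up to sign, a positive multiple of the number obtained at step $i-1$. This proves (a).

Property (1) is (a) for $i=q$. For property (2), let $D_0$ and $D_1$ be the chambers containing $C_0$ and $C_1$. They are separated by $P_1$ alone, and they are preserved by $\Lambda_0\cap G_q$ and $\Lambda_1\cap G_q$ respectively.
\end{proof}

\subsection{Balancing}
The following lemma completes the proof of Theorem~\ref{thm:balanced}.

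\begin{lemma}\label{lem:label}
Consider a wall system for a uniform arithmetic lattice $\Gamma$ of simplest type. Assume that its separation $L$ is large enough in terms of $\kappa_1,\dots,\kappa_k$. Then for every $n$ it is $n$-balanced for a subgroup of finite index.
\end{lemma}
\begin{proof}
The map $\gamma\mapsto\sigma_j(\gamma D_0)$ is a homomorphism, and its kernel preserves $\sigma_j$. We may thus assume that all the $\sigma_j$ are $\Gamma$-invariant. It is enough to construct $\ell$ for each index $j$ separately. Let $T$ be the graph whose vertices are the walls of index $j$ and whose edges are the crossing pairs.

\emph{The graph $T$ is a forest, and the union of the walls of each component is quasiconvex.}
Let $Q_0,\dots,Q_r$ be a path in $T$ without backtracking, and let $x\in Q_0$ and $y\in Q_r$. Choose points $z_i\in Q_{i-1}\cap Q_i$ minimizing the length of the broken geodesic $x,z_1,\dots,z_r,y$.
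For $1\leq i<r$, the segment $[z_i,z_{i+1}]$ joins the distinct walls $Q_{i-1}$ and $Q_{i+1}$, which belong to the same family. So it has length at least $L$.

Suppose that the two segments at $z_i$ are nondegenerate, and let $\tau,\tau'$ be their unit directions from $z_i$. By minimality, the components of $\tau$ and $\tau'$ along $Q_{i-1}\cap Q_i$ are opposite. The remaining components lie on two lines making an angle $\arccos\kappa_j$. Hence $\la\tau,\tau'\ra\leq\kappa_j$.

The broken geodesic thus has angles at least $\arccos\kappa_j$, and all its segments except possibly the first and last have length at least $L$. For $L$ large in terms of $\kappa_j$, the local-to-global principle~\cite[Chapter 3]{CDP90} shows that it is a quasigeodesic, with constants independent of $r$.
A cycle in $T$, travelled many times, would give arbitrarily long such quasigeodesics with $x=y$. So $T$ is a forest. The broken geodesic lies in $Q_0\cup\dots\cup Q_r$, which gives quasiconvexity.

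\emph{The labels.} On each component $T_0$ of $T$, equation~\eqref{eq:label} has a solution $\ell$ with values in $\Z/n\Z$, unique up to an additive constant. The stabilizer $K$ of $T_0$ is quasiconvex, and it acts on the solutions through a homomorphism $K\to\Z/n\Z$. The kernel $K'$ has finite index in $K$, so it is quasiconvex and hence separable.
There are finitely many $\Gamma$-orbits of components. So there is a normal subgroup $\Gamma'$ of finite index in $\Gamma$ such that $\Gamma'\cap K\subset K'$ for one component in each orbit. By normality this holds for every component. Choose a solution on one component in each $\Gamma'$-orbit, and transport it by $\Gamma'$. The result is a $\Gamma'$-invariant solution of~\eqref{eq:label}.
\end{proof}

\section{Existence of almost-Fuchsian representations with nonzero Euler class}
We first prove a statement valid for both signs.

\begin{theorem}\label{thm:existence}
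Let $\eps=\pm1$, and let $p,q,M_0,d,\eta$ be as in Theorem~A. There are a finite cover $M$ of $M_0$, a nonzero class $e\in H^q(M;\Q)$ and representations $\rho_1,\dots,\rho_d:\pi_1M\to\SO_0(V)$ with the following property. Each $\rho_a$ admits an equivariant maximal spacelike immersion $f_a:\H^p\to X$ with $\sup\|\II_{f_a}\|<\eta$, whose normal bundle is orientable with Euler class $a\cdot e$.
\end{theorem}
\begin{proof}
Take $\delta$ from Proposition~\ref{prop:maximal}, $\lambda_0$ from Theorem~\ref{thm:fold}, and a wall system from Theorem~\ref{thm:balanced}. Choose a multiple $n$ of $4$ so large that $n>4d$ and
\begin{equation*}
\sin\frac{2\pi d}{n}<\frac{\kappa_j\lambda_0^2}{1-\eps\lambda_0^2}\qquad\text{for all }j\,.
\end{equation*}
Pass to a finite cover $M$ for which the system is $n$-balanced. Its class $c$ is still nonzero, since finite covers are injective on rational cohomology.

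For $1\leq a\leq d$, set
\begin{equation*}
\omega_1=\frac\pi2+\frac{2\pi\eps a}{n}\,,\qquad\omega_j=\frac\pi2+\frac{2\pi\eps}{n}\quad(j\geq2)\,.
\end{equation*}
These angles lie in $\frac{2\pi}{n}\Z\cap(0,\pi)$. With $\lambda_j=\lambda'_j$, equation~\eqref{eq:gauss} becomes
\begin{equation*}
\frac{\kappa_j\lambda_j^2}{1-\eps\lambda_j^2}=\sin\Big|\omega_j-\frac\pi2\Big|\,,
\end{equation*}
and it has a solution in $(0,\lambda_0)$ by the choice of $n$.
Theorem~\ref{thm:fold} gives a representation $\rho_a$ and an equivariant $\delta$-Fuchsian immersion. Its normal bundle has Euler class $a\cdot e$, where $e=(4\eps/n)^kc$. Proposition~\ref{prop:maximal} turns it into the required immersion $f_a$.
Finally, $\rho_a$ preserves the orientation of each summand of~\eqref{eq:split}, so it takes values in $\SO_0(V)$.
\end{proof}

\begin{proof}[Proof of Theorem~A and Corollary~\ref{cor:components}]
Take $\eps=-1$ in Theorem~\ref{thm:existence}. By Theorem~\ref{thm:known}, $f_a$ is an embedding, $\rho_a$ is $\H^{p,q}$-convex cocompact, and the image of $f_a$ is $S_{\rho_a}$. This proves Theorem~A.

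Every representation $\rho$ in the component of $\rho_a$ is $\H^{p,q}$-convex cocompact, hence discrete and faithful. Its bundle $N(\rho)$ is orientable with Euler class $\pm a\cdot e$. So the $d$ components are distinct, and $\rho$ is irreducible by Proposition~\ref{prop:constraints}. The class $e$ is nonzero in every finite cover, so the same argument applies to subgroups of finite index.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dense}]
Let $D_0,D_1$ be as in Theorem~\ref{thm:balanced}, take $D_0$ as base chamber, and let $P$ be the wall separating them. By~\eqref{eq:equiv}, $\rho_a(\gamma)=\gamma$ on the stabilizer of $D_0$, and $\rho_a(\gamma)=R_P\gamma R_P$ on the stabilizer of $D_1$.

The Lie algebra $\mathfrak h$ of the Zariski closure of $\rho_a(\pi_1M)$ therefore contains $\so(p,1)$. As a module over $\so(p,1)$,
\begin{equation*}
\so(V)=\so(p,1)\oplus(\R^{p,1}\otimes\R^q)\oplus\so(q)\,.
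\end{equation*}
Hence $\mathfrak h=\so(p,1)\oplus(\R^{p,1}\otimes U)\oplus\mathfrak l$ for a subspace $U\subset\R^q$ and a subalgebra $\mathfrak l\subset\so(q)$ preserving $U$. Then $\mathfrak h$ preserves $\R^{p,1}\oplus U$. Since $\rho_a$ is irreducible on subgroups of finite index, $U=\R^q$. As $\R^{p,1}\otimes\R^q$ generates $\so(V)$, the representation $\rho_a$ is Zariski dense.

Now vary $\lambda_1$, and adjust $\lambda_1'$ so that~\eqref{eq:gauss} still holds. This gives a path of representations through $\rho_a$. The attracting lines of the images of the two stabilizers span $\R^{p,1}$ and $R_P\R^{p,1}$ respectively. Let $\Pi_0,\Pi_1$ be the orthogonal projections onto these two spaces. The number $\tr(\Pi_0\Pi_1)$ is an invariant of the conjugacy class of the representation. By~\eqref{eq:reflection} it equals $p+(1+2\lambda_1^2)^2$, which is not constant along the path.
\end{proof}

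It would be interesting to know whether Gothen components exist for a lattice whose quotient contains no closed immersed totally geodesic hypersurface. We also do not know, for $p=q\geq4$, how large the Euler number can be compared with the volume of $M$.

\appendix
\section{Hyperbolic vector bundles over hyperbolic manifolds}
Taking $\eps=1$ extends the disc bundles of~\cite{GLT88,Bro24} to bases of every dimension and to every even rank not exceeding that dimension.

\begin{theorem}\label{thm:hyp}
Let $p,q,M_0,d,\eta$ be as in Theorem~A. There are a finite cover $M$ of $M_0$, a nonzero class $e\in H^q(M;\Q)$ and faithful convex cocompact representations $\rho_1,\dots,\rho_d:\pi_1M\to\SO_0(p+q,1)$ such that:
\begin{enumerate}
\item $\rho_a$ admits an equivariant minimal embedding $f_a:\H^p\to\H^{p+q}$ with $\sup\|\II_{f_a}\|<\eta$.
\item The quotient of $\H^{p+q}$ by $\rho_a$ is diffeomorphic to the total space of an oriented vector bundle of rank $q$ over $M$, with Euler class $a\cdot e$.
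\item The associated sphere bundle carries a uniformizable flat conformal structure.
\end{enumerate}
\end{theorem}

Discreteness is no longer automatic in this signature. It comes from the almost-Fuchsian criterion, see~\cite{Uhl83} for surfaces in $\H^3$ and~\cite{Bro26} in general.

\begin{proposition}\label{prop:AF}
A complete immersion into a real hyperbolic space whose second fundamental form satisfies $\sup\|\II\|<1$ is a quasi-isometric embedding. Its normal exponential map is a diffeomorphism onto the hyperbolic space.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:hyp}]
We may assume $\eta<1$. Apply Theorem~\ref{thm:existence} with $\eps=1$. By Proposition~\ref{prop:AF}, $f_a$ is a quasi-isometric embedding, so $\rho_a$ is faithful and convex cocompact. The normal exponential map is equivariant, and identifies the quotient with the normal bundle of $f_a$. This gives (1) and (2).

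The boundary of the $r$-neighborhood of $f_a(\H^p)$ has principal curvatures at least $\tanh(r-\operatorname{artanh}\eta)$. It is therefore strictly convex for large $r$. Its outward normal flow identifies the unit normal bundle with the conformal boundary of the quotient, which gives (3).
\end{proof}

For $p=q$ even, we obtain convex cocompact hyperbolic manifolds of dimension $2p$ which retract onto a closed hyperbolic $p$-manifold of nonzero self-intersection.

\begin{thebibliography}{BBD12}
\bibitem[Bar15]{Bar15} T. Barbot, \emph{Deformations of Fuchsian AdS representations are quasi-Fuchsian}, J. Differential Geom. 101 (2015), 1--46.
\bibitem[BBD12]{BBD12} T. Barbot, F. Bonsante, J. Danciger, W. Goldman, F. Gu\'eritaud, F. Kassel, K. Krasnov, J.-M. Schlenker, A. Zeghib, \emph{Some open questions on anti-de Sitter geometry}, arXiv:1205.6103.
\bibitem[Bel97]{Bel97} I. Belegradek, \emph{Some curious Kleinian groups and hyperbolic $5$-manifolds}, Transform. Groups 2 (1997).
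\bibitem[Bel98]{Bel98} I. Belegradek, \emph{Intersections in hyperbolic manifolds}, Geom. Topol. 2 (1998).
\bibitem[BHW11]{BHW11} N. Bergeron, F. Haglund, D. Wise, \emph{Hyperplane sections in arithmetic hyperbolic manifolds}, J. Lond. Math. Soc. 83 (2011).
\bibitem[BK25]{BK25} J. Beyrer, F. Kassel, \emph{$\H^{p,q}$-convex cocompactness and higher higher Teichm\"uller spaces}, Geom. Funct. Anal. 35 (2025), 1223--1312.
\bibitem[Bro23]{Bro23} S. Bronstein, \emph{Almost-Fuchsian structures on disk bundles over a closed surface}, preprint (2023).
\bibitem[Bro24]{Bro24} S. Bronstein, \emph{Almost-Fuchsian representations in $\PU(2,1)$}, arXiv:2411.16261.
\bibitem[Bro26]{Bro26} S. Bronstein, \emph{On almost-Fuchsian submanifolds of Hadamard spaces and the asymptotic Plateau problem}, Ann. Inst. Fourier, online first (2026).
\bibitem[CTT19]{CTT19} B. Collier, N. Tholozan, J. Toulisse, \emph{The geometry of maximal representations of surface groups into $\SO_0(2,n)$}, Duke Math. J. 168 (2019).
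\bibitem[CDP90]{CDP90} M. Coornaert, T. Delzant, A. Papadopoulos, \emph{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441, Springer, 1990.
\bibitem[DGK18]{DGK18} J. Danciger, F. Gu\'eritaud, F. Kassel, \emph{Convex cocompactness in pseudo-Riemannian hyperbolic spaces}, Geom. Dedicata 192 (2018), 87--126.
\bibitem[Got01]{Got01} P. Gothen, \emph{Components of spaces of representations and stable triples}, Topology 40 (2001).
\bibitem[GLT88]{GLT88} M. Gromov, H. B. Lawson, W. Thurston, \emph{Hyperbolic $4$-manifolds and conformally flat $3$-manifolds}, Publ. Math. IH\'ES 68 (1988).
\bibitem[HW08]{HW08} F. Haglund, D. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008).
\bibitem[JM87]{JM87} D. Johnson, J. Millson, \emph{Deformation spaces associated to compact hyperbolic manifolds}, in Discrete groups in geometry and analysis, Progr. Math. 67, Birkh\"auser, 1987.
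\bibitem[Kap89]{Kap89} M. Kapovich, \emph{Flat conformal structures on three-dimensional manifolds: the existence problem. I}, Siberian Math. J. 30 (1989).
\bibitem[Kui88]{Kui88} N. Kuiper, \emph{Hyperbolic $4$-manifolds and tesselations}, Publ. Math. IH\'ES 68 (1988).
\bibitem[LM19]{LM19} G.-S. Lee, L. Marquis, \emph{Anti-de Sitter strictly GHC-regular groups which are not lattices}, Trans. Amer. Math. Soc. 372 (2019).
\bibitem[Mil76]{Mil76} J. Millson, \emph{On the first Betti number of a constant negatively curved manifold}, Ann. of Math. 104 (1976).
\bibitem[MR81]{MR81} J. Millson, M. S. Raghunathan, \emph{Geometric construction of cohomology for arithmetic groups I}, Proc. Indian Acad. Sci. Math. Sci. 90 (1981).
\bibitem[Min06]{Min06} A. Minasyan, \emph{Separable subsets of GFERF negatively curved groups}, J. Algebra 304 (2006).
\bibitem[Mis74]{Mis74} A. S. Mishchenko, \emph{Infinite-dimensional representations of discrete groups, and higher signatures}, Izv. Akad. Nauk SSSR Ser. Mat. 38 (1974).
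\bibitem[MST23]{MST23} D. Monclair, J.-M. Schlenker, N. Tholozan, \emph{Gromov--Thurston manifolds and anti-de Sitter geometry}, arXiv:2310.12003.
\bibitem[SST23]{SST23} A. Seppi, G. Smith, J. Toulisse, \emph{On complete maximal submanifolds in pseudo-hyperbolic space}, arXiv:2305.15103.
\bibitem[Uhl83]{Uhl83} K. Uhlenbeck, \emph{Closed minimal surfaces in hyperbolic $3$-manifolds}, in Seminar on minimal submanifolds, Ann. of Math. Stud. 103, Princeton, 1983.
\bibitem[Wie18]{Wie18} A. Wienhard, \emph{An invitation to higher Teichm\"uller theory}, Proceedings of the ICM, Rio de Janeiro, 2018.
\end{thebibliography}
\end{document}
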